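\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\sS}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fD}{\mathfrak D}
\newcommand{\ii}{\mathrm i}
\newcommand{\vfi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Leb}{\operatorname{Leb}}
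\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Id}{\operatorname{Id}}

\title[Robust non-uniform expansion]
{Robust non-uniform expansion on manifolds whose tangent bundle splits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed connected manifold of dimension at least three whose tangent bundle splits carries an open set of smooth non-uniformly expanding maps with critical points. Each of these maps is topologically exact and preserves a mixing probability equivalent to volume, with all Lyapunov exponents positive. This includes the three-sphere. When the Euler characteristic vanishes, such open sets occur in every homotopy class and accumulate uniformly on every chain recurrent continuous map. When both summands have rank at least two, as for $\sS^2\times\sS^2$ and $\sS^7$, the open set can be chosen so that none of its maps has a uniformly expanding direction.
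\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and statements of the results}

Uniform expansion is a rigid property. By the work of Shub \cite{Sh} and Gromov \cite{Gr81}, a closed manifold with an expanding map is homeomorphic to an infra-nilmanifold. Expansion along Lebesgue almost every orbit is a much weaker requirement. Together with some control of the recurrence to the critical set, it still yields absolutely continuous invariant measures with good statistical properties; see \cite{Al,ABV,Go}.

This theory has few robust examples. Viana \cite{Vi} found an open set of maps of the cylinder with critical points and two positive Lyapunov exponents, by driving a quadratic map with an expanding map of the circle; see also \cite{Al,AV}. Alves, Bonatti and Viana \cite{ABV} obtained open sets of local diffeomorphisms by deforming expanding maps. Recently Andersson \cite{An} constructed stably ergodic conservative examples in some homotopy classes of the torus that contain no expanding map. All these constructions start from a linear endomorphism of a torus or from an expanding map. A Viana map can be placed in any manifold as a small attractor, but this tells us nothing about maps whose physical measure fills the manifold.

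Araujo, Castro, Pacifico and Pinheiro \cite{ACPP} went in a new direction. As the base of their multidimensional Rovella-like attractor they built a non-uniformly expanding map of a sphere-like space, with critical points and with no uniformly expanding direction. Their example is not robust. Guided by Viana's maps, they conjectured that a physical measure with positive exponents survives all perturbations that do not send the critical set to a given sink, and they pointed to the interaction between expansion and a multidimensional critical set as the main difficulty. Two general questions lie behind their work. Which manifolds carry \emph{robust} non-uniform expansion with a fully supported measure? Can it coexist with critical points when no direction is uniformly expanded?

We show that a condition on the tangent bundle is enough for the first, and that the answer to the second is yes. Throughout, $M$ is a closed connected smooth manifold of dimension $d\ge3$, and $\Leb$ is a Riemannian volume on it.

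\begin{definition}\label{def:viana}
A $C^2$ map $g:M\to M$ is \emph{Viana-like} if
\begin{enumerate}
\item it has critical points and is topologically exact;
\item it is non-uniformly expanding: there is $\lambda>0$ such that
\[
\liminf_{n\to\infty}\frac1n\sum_{j=0}^{n-1}\log\|Dg(g^jx)^{-1}\|^{-1}\ge\lambda
\quad\text{for $\Leb$-almost every }x;
\]
\item it has a unique absolutely continuous invariant probability $\mu$, which is mixing and equivalent to $\Leb$;
\item for H\"older $u$ and bounded $v$ there are $C,c>0$ such that
\[
\Big|\int u\cdot v\circ g^n\,d\mu-\int u\,d\mu\int v\,d\mu\Big|\le Ce^{-cn^{1/5}}\quad\text{for all }n\ge0.
\]
\end{enumerate}
\end{definition}

In this case $\mu$ is a physical measure, its basin has full volume, and its $d$ Lyapunov exponents are at least $\lambda$. In the statements below, $R$ is an integer that depends only on $d$.

\begin{maintheorem}\label{thm:A}
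Let $\vfi:M\to M$ be continuous. Suppose that $\vfi^*F\cong F$ for some subbundle $F$ of $TM$ with $0<\operatorname{rank}F<d$. Then the homotopy class of $\vfi$ contains a non-empty $C^R$-open set of Viana-like maps. If $\vfi$ is chain recurrent, then so does every $C^0$-neighbourhood of $\vfi$.
\end{maintheorem}

The identity satisfies both hypotheses as soon as $TM$ splits. If the Euler characteristic vanishes, then $TM$ contains a trivial line bundle and every $\vfi$ satisfies the first hypothesis. Since chain recurrence passes to uniform limits, we obtain the following.

\begin{corollary}
Suppose that $\chi(M)=0$, as happens whenever $d$ is odd. Then every homotopy class of self-maps of $M$ contains $C^R$-robustly Viana-like maps. A continuous self-map of $M$ is a uniform limit of such maps if and only if it is chain recurrent.
\end{corollary}

Thus $\sS^3$ carries robustly non-uniformly expanding maps of every degree. Critical points cannot be avoided there, because a local diffeomorphism of a simply connected closed manifold is a diffeomorphism.

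The maps we construct for Theorem~\ref{thm:A} have a uniformly expanded cone field, as Viana's do. Our second result removes this feature. It is a robust counterpart of the endomorphism of \cite{ACPP}.

\begin{maintheorem}\label{thm:B}
Suppose that $TM$ has a subbundle of rank $k$ with $2\le k\le d-2$. Then every $C^0$-neighbourhood of the identity contains a non-empty $C^R$-open set of Viana-like maps, none of which has a uniformly expanding direction.
\end{maintheorem}

This applies, for instance, to $\sS^2\times\sS^2$, to $\CC P^3$ and to $\sS^{4n+3}$ for $n\ge1$.

The proofs face two difficulties. The first is that $M$ need not fibre over a manifold with an expanding map, so there is nothing to drive the critical directions. We replace the base dynamics by rapidly oscillating phases, defined on small charts. They do not match on overlaps, but they combine into maps from $M$ to a sphere that move almost along the Hopf circles. This is modelled on the universal connection of Narasimhan and Ramanan \cite{NR}. Convex integration \cite{Gr86} then turns the Hopf circles into loops of $M$ transverse to a complement of $F$. The closest results on transverse maps concern a fixed bracket-generating distribution \cite{Gr86,PS,Bh}. We build the distribution together with the loops, which makes the argument short.

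The second difficulty is to control the recurrence to a critical set that may have singular points and arbitrary corank. We arrange that, at the scale of the oscillations, the Jacobian is close to a trigonometric polynomial that does not vanish identically on any plane of an invariant cone field. The use of a fast direction as a source of randomness comes from \cite{Vi}; see also \cite{BC}. The regions without expansion in Theorem~\ref{thm:B} are handled with the volume counting of Bonatti and Viana \cite{BV} and a variant of the hyperbolic times of Alves \cite{Al}. The measure is then provided by theorems of \cite{ABV} and of Gou\"ezel \cite{Go}.

\subsection{Preliminary definitions and a conjecture}\label{sec:defs}

A map $g$ is \emph{topologically exact} if every non-empty open set $U$ satisfies $g^n(U)=M$ for some $n$. An \emph{$\epsilon$-chain} of $\vfi$ with $n\ge1$ steps is a sequence $x_0,\dots,x_n$ with $\dist(\vfi(x_j),x_{j+1})<\epsilon$. The map $\vfi$ is \emph{chain recurrent} if, for each $\epsilon>0$, every point is joined to itself by an $\epsilon$-chain.

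A \emph{uniformly expanding direction} of $g$ is a continuous $Dg$-invariant subbundle of constant positive rank, defined over the space of full orbits $(x_n)_{n\in\mathbb Z}$, on which $|Dg^nv|\ge c\sigma^n|v|$ for some $c>0$, $\sigma>1$ and all $n\ge0$.

We embed $M$ in $\RR^N$, $N=2d+1$, and use the induced metric. We write $\Pi$ for the nearest point retraction onto $M$, and $\Pi_x(v)=\Pi(x+v)$ for the chart defined on small vectors $v\in T_xM$. A linear map defined on $T_xM$ is extended to $\RR^N$ by zero on the normal space. We set
\[
r=2\cdot3^{N^2(d+1)},\qquad R=r+2.
\]
Near each of its points $x$, an immersed submanifold $D$ is the graph of a map $h$ from $T_xD$ to its orthogonal complement in $\RR^N$. By the \emph{curvature} of $D$ at $x$ we mean $\max_{2\le j\le r+1}\|D^jh(0)\|$.

A \emph{projection} onto a subbundle $F$ is a smooth bundle map $\pi:TM\to F$ equal to the identity on $F$. It defines the cone fields
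\[
\cC^K=\{v\in TM:|v|\le K|\pi v|\}.
\]

If $Dg$ maps the non-zero vectors of $\cC^K$ to non-zero vectors of $\cC^K$, with $K\ge1$, then $\pi\circ Dg$ is an isomorphism from $F$ to $g^*F$. So the hypothesis on $\vfi$ in Theorem~\ref{thm:A} is necessary among maps with such an invariant cone field. Moreover, Lizana, Potrie, Pujals and Ranter \cite{LPPR} proved that a $C^1$-robustly transitive map with critical points has a dominated splitting, and deduced that even-dimensional spheres carry no $C^1$-robustly transitive map; see \cite{LR} for surfaces. We expect the same obstruction in our setting.

\begin{conjecture}
If $TM$ does not split, then no non-empty $C^\infty$-open set of self-maps of $M$ consists of Viana-like maps.
\end{conjecture}

We do not prove this, nor do we decide the conjectures of \cite{ACPP}, which concern the unfolding of one particular vector field.

\subsection{Organization of the text}

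Section~\ref{sec:construction} contains the construction of the maps. In Section~\ref{sec:properties} we study their action on discs tangent to the cone field and bound the recurrence to the critical set. Exactness is proved in Section~\ref{sec:measure}, where we deduce Theorems~\ref{thm:A} and~\ref{thm:B}. The convex integration step is in Appendix~\ref{sec:appendix}.

\section{The construction}\label{sec:construction}

Fix a smooth subbundle $F$ of rank $k$, with $k\ge1$ and $m:=d-k\ge2$. Fix also $\epsilon>0$, small in terms of $M$ and $F$. We treat two cases together.
\begin{itemize}
\item[] \emph{Case A:} $\vfi$ is a continuous map with $\vfi^*F\cong F$.
\item[] \emph{Case B:} $\vfi$ is the identity and $k\ge2$.
\end{itemize}
The maps will depend on a large frequency $L$. Let $\Sigma$ be empty in Case A, and let it consist of two points $p_1,p_2$ in Case B. We write
\[
V_s=\{x:\dist(x,\Sigma)<s/L\},\qquad
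\Delta=L^{-2d}(\det Dg)^2,\qquad
\Delta_x(v)=\Delta(\Pi_x(v/L)).
\]
The sets $V_s$ are empty in Case A.

\begin{proposition}\label{pr:maps}
There are a projection $\pi$ onto $F$, a cone field $\cC=\cC^K$ with $K\ge8$, and a constant $H\ge2$ with the following property. For every $\rho>0$ and every large enough $L$, there is a non-empty $C^R$-open set $\cU$ of maps $g$, at distance less than $6\epsilon$ from $\vfi$, such that:
\begin{enumerate}
\item[(P1)] $Dg(\cC)\subset\cC$, and $|Dg\,v|\ge|v|/H$ for $v\in\cC$. The volume of every $k$-plane in $\cC$ is multiplied by at least $L/H$. Moreover $\|Dg\|\le HL$ and $\|D^2g\|\le L^H$.
\item[(P2)] Outside $V_1$ we have $|Dg\,v|\ge L|v|/H$ for $v\in\cC$, and $\|D^2g\|\le HL^2$.
\item[(P3)] If a $k$-dimensional submanifold is tangent to $\cC$ and has curvature at most $L$ at $x$, then its image has curvature at most $H$ at $g(x)$.
\item[(P4)] Every $x\in M$ satisfies one of the following:
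\begin{enumerate}
\item[(a)] $x\in V_1$ and $\Delta(x)\ge L^{-H}$;
\item[(b)] the $C^{r+1}$ norm of $\Delta_x$ on $\{|v|\le1/H\}$ is at most $H$, and the restriction of $\Delta_x$ to each $k$-plane in $\cC_x$ has at $0$ a derivative, of some order $0\le j\le r$, of norm at least $1/H$.
\end{enumerate}
\item[(P5)] The map $g$ has critical points, and $g(B(x,\rho))\supset B(\vfi(x),\epsilon)$ for all $x$.
\item[(P6)] In Case B, $g$ has two hyperbolic fixed points. The first has exactly one expanding eigenvalue. The second has exactly two, and they are not real.
\end{enumerate}
\end{proposition}

It is essential that $H$ does not depend on $\rho$ or $L$. The proof occupies the rest of this section.

\subsection{Transverse leaves}

Let $Z$ be the unit sphere of $\CC^{d+1}$, with standard basis $\mathbf e_0,\dots,\mathbf e_d$. For a map $G$ defined on $M\times Z^J$, let $\partial_lG$ be its derivative along the circle action $\zeta_l\mapsto e^{\ii s}\zeta_l$ on the $l$-th copy of $Z$. The next statement is proved in Appendix~\ref{sec:appendix}. It is the only place where we need $m\ge2$.

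\begin{proposition}\label{pr:loops}
There are sections $w_1,\dots,w_J$ of $F$ with $\sum_l\langle w_l,u\rangle w_l=u$ for all $u\in F$, a projection $\pi$ onto $F$ with $\|\pi\|\le2$, numbers $\tau_l>0$ and a smooth map $G:M\times Z^J\to M$ such that, for all $(y,\zeta)$,
\[
\dist(G(y,\zeta),y)<\frac\epsilon3,\qquad
\sum_{l=1}^J\big|\tau_l^{-1}\pi\big(\partial_lG(y,\zeta)\big)-w_l(y)\big|<\frac1{10}.
\]
\end{proposition}

Here, as below, vectors at different points are compared in $\RR^N$. For $y\in M$ and $\zeta\in Z^J$ define $\Gamma_{y,\zeta}:F_y\to M$ by
\[
\Gamma_{y,\zeta}(u)=G\Big(y,\big(e^{\ii\langle w_l(y),u\rangle/\tau_l}\zeta_l\big)_l\Big).
\]
Since $|w_l|\le1$, there is $K_0\ge1$ such that, at every point of $F_y$,
\begin{equation}\label{eq:leaf}
|\pi D\Gamma_{y,\zeta}\,u-u|\le|u|/10,\qquad |D\Gamma_{y,\zeta}\,u|\le K_0|u|\qquad(u\in F_y).
\end{equation}
So $\Gamma_{y,\zeta}$ is an immersion transverse to $E:=\ker\pi$. We set $K=8K_0$ and $\cC=\cC^K$.

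\subsection{The local models}

We first describe what our map will look like at scale $1/L$. Let $\varpi_y:\RR^N\to E_y$ be the extension of $\Id-\pi_y$. For a small parameter $\nu>0$ put
\[
W(y,P)=\Pi(y+\nu^2\varpi_yP),\qquad y\in M,\quad P\in\RR^N\text{ bounded}.
\]
Enumerate the triples $(a,b,c)$, with $1\le a,b\le N$ and $0\le c\le d$, by an index $\iota=1,\dots,N^2(d+1)$. Put $n_{abc}=n_\iota=10^\iota K$.

A \emph{datum} consists of points $x,y\in M$, a linear isometry $A:F_x\to F_y$, a point $\zeta\in Z^J$, a unit vector $(\chi_0,\dots,\chi_d)\in\RR^{d+1}$, unit vectors $\xi_0,\dots,\xi_d\in F_x$, and angles $t_{abc}$. The space of data is compact. For $v\in T_xM$ let
\begin{gather*}
\ell_{abc}(v)=n_{abc}\langle\xi_c,\pi v\rangle+v_b,\qquad z(v)=\Gamma_{y,\zeta}(\nu A\pi v),\\
P_a(v)=\sum_{b,c}\chi_c\sin(\ell_{abc}(v)+t_{abc}),\qquad
Q_{ab}(v)=\sum_c\chi_c\cos(\ell_{abc}(v)+t_{abc}),
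\end{gather*}
where $v_b$ is the $b$-th coordinate in $\RR^N$. The \emph{local model} of the datum is
\[
\Phi:T_xM\to M,\qquad\Phi(v)=W(z(v),P(v)).
\]
For small $\nu$ it takes values in $B(y,2\epsilon/3)$. Thus $\det D\Phi$ is defined once we orient this ball and $T_xM$.

\begin{lemma}\label{le:model}
For every small enough $\nu$ there are $c_0,R_0>0$ such that all local models have the following properties.
\begin{enumerate}
\item For $v\in\cC^{2K}_x$,
\[
|\pi D\Phi(0)v-\nu A\pi v|\le\tfrac\nu5|\pi v|,\qquad|D\Phi(0)v|\le2K_0\nu|\pi v|.
\]
In particular $D\Phi(0)$ maps $\cC^{2K}$ into $\cC^{K/3}$.
\item The restriction of $(\det D\Phi)^2$ to each $k$-plane in $\cC_x$ has at $0$ a derivative of order at most $r$ and of norm at least $c_0$.
\item On $\{|v|\le R_0\}$, the function $\det D\Phi$ takes values above $c_0$ and below $-c_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
All derivatives of $z$ and $P$ are bounded uniformly in $\nu$ and in the datum. Hence
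\begin{equation}\label{eq:DPhi}
D\Phi=\nu\,(\Id+O(\nu^2))\,D\Gamma_{y,\zeta}\,A\pi+\nu^2\varpi_z\,DP+O(\nu^4),
\end{equation}
and the error estimates hold in every $C^j$ norm. Together with \eqref{eq:leaf} this gives (1).

On $E_x$ the first term of \eqref{eq:DPhi} vanishes and $DP=Q$. Therefore, as $\nu\to0$,
\[
\nu^{-1}D\Phi(v)|_{F_x}\to D\Gamma_{y,\zeta}(0)A,\qquad
\nu^{-2}D\Phi(v)|_{E_x}\to\varpi_{z(0)}Q(v)|_{E_x}.
\]
The convergence is in every $C^j$ norm on bounded sets of $v$, uniformly in the datum. The first limit does not depend on $v$ and is transverse to $E_{z(0)}$. It follows that $\nu^{-k-2m}\det D\Phi$ converges in the same sense to a non-zero constant multiple $\cJ(v)$ of
\[
\det\big(\varpi_{z(0)}Q(v):E_x\to E_{z(0)}\big).
\]

Regard this determinant as a polynomial in the quantities $\cos(\ell_\iota+t_\iota)$. It is affine in each of them, because each multiplies a matrix of rank at most one. It has no constant term. It is not the zero polynomial: some $\chi_c$ is non-zero, so $Q$ runs over all $N\times N$ matrices when the cosines are replaced by free real variables.

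Let $T\subset\cC_x$ be a $k$-plane, normed by $|\pi v|$. The norm of $\ell_\iota|_T$ differs from $10^\iota K$ by at most $K$. It is therefore more than twice the sum of the norms of the preceding forms. So the forms $\sum_\iota\sigma_\iota\ell_\iota|_T$, with $\sigma_\iota\in\{-1,0,1\}$, are pairwise distinct. Expanding the cosines into exponentials, we see that $\cJ|_T$ is a non-zero real trigonometric polynomial, with no constant term and at most $r/2$ frequencies.

Such a function takes both signs, because its mean is zero. It vanishes at $0$ to order less than $r/2$: restrict it to a line on which the frequencies remain distinct and use the Vandermonde determinant. Hence $\cJ^2|_T$ has at $0$ a non-zero derivative of order at most $r$. The set of pairs formed by a datum and a plane is compact, so these statements hold with uniform bounds. They pass to $\det D\Phi$ for small $\nu$, which proves (2) and (3).
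\end{proof}

We now fix $\nu$, small enough for this lemma and for the estimates of Section~\ref{sec:saddles}. Those involve only the objects chosen so far.

\subsection{The basic map}\label{sec:basic}

Let $\rho>0$ be given. Reducing it, we may assume that $\vfi$ sends points at distance less than $\rho$ to points at distance less than $\epsilon$. Choose finitely many disjoint small closed balls, away from $\Sigma$, such that every ball of radius $\rho$ contains one of them. Approximating $\vfi$ and then changing it near these balls, we find a smooth map $\vfi'$ with $\dist(\vfi',\vfi)<5\epsilon$ such that
\begin{equation}\label{eq:Y}
\text{each chosen ball $Y$, with centre $x_Y$, is mapped diffeomorphically onto }\overline B(\vfi(x_Y),3\epsilon).
\end{equation}
Since $\vfi'$ is homotopic to $\vfi$, there is a continuous family of isometries $A_x:F_x\to F_{\vfi'(x)}$.

Put $t_{aa}=0$, and let $t_{ab}$ be a right angle for $a\ne b$. In Case B we make three further choices. We let $A_x$ be the isometric polar factor of the orthogonal projection $F_x\to F_{\vfi'(x)}$, which is $1/20$-close to the identity because $\epsilon$ is small. We fix a unit vector in each $F_{p_i}$. Finally, let $\zeta^0=(\mathbf e_0,\dots,\mathbf e_0)$ and $P^0_a=\sum_b\sin t_{ab}$. The map $y\mapsto W(G(y,\zeta^0),P^0)$ is $\epsilon$-close to the identity, hence onto. We fix a preimage $y_i$ of $p_i$ and require that $\vfi'(p_i)=y_i$. The unit vectors and the points $y_i$ are chosen independently of $\rho$.

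Next take a triangulation of $M$ of small mesh $\eta$, having the points of $\Sigma$ among its vertices. Let $x_j$ be the barycentres of its simplices, and let $c(j)\in\{0,\dots,d\}$ be the dimension of the corresponding simplex. The open stars of the $x_j$ in the barycentric subdivision cover $M$, and stars with the same value of $c(j)$ are disjoint. Choose smooth functions $\chi_j\ge0$, compactly supported in these stars, with $\sum_j\chi_j^2=1$. Choose unit vectors $\xi_j\in F_{x_j}$, using those already fixed at the points of $\Sigma$. With $v_j(x)=L(x-x_j)\in\RR^N$, define
\begin{align*}
\zeta_l(x)&=\sum_j\chi_j(x)\exp\Big(\frac{\ii\nu}{\tau_l}\big\langle w_l(\vfi'(x_j)),A_{x_j}\pi_{x_j}v_j(x)\big\rangle\Big)\,\mathbf e_{c(j)},\\
P_a(x)&=\sum_{j,b}\chi_j(x)\sin\Big(n_{abc(j)}\langle\xi_j,\pi_{x_j}v_j(x)\rangle+(v_j(x))_b+t_{ab}\Big).
\end{align*}
For each value of $c(j)$, at most one $\chi_j(x)$ is non-zero. So $\zeta_l(x)\in Z$, and we may define
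\[
f(x)=W\big(G(\vfi'(x),\zeta(x)),P(x)\big).
\]
We have $\dist(f,\vfi')<2\epsilon/3$.

\begin{lemma}\label{le:close}
Given a radius and a tolerance, the following holds if $\eta$ is small enough and then $L$ is large enough. For every $x\in M$, the map $v\mapsto f(\Pi_x(v/L))$ is within that tolerance of a local model, in the $C^R$ norm on the ball of that radius in $T_xM$.
\end{lemma}

\begin{proof}
Substitute $\Pi_x(v/L)$ for $x$ in the definitions. For fixed $\eta$, up to errors of order $1/L$ in the $C^R$ norm, the functions $\chi_j$ and $\vfi'$ become constant and $v_j$ becomes $v_j(x)+v$. Only the indices with $\chi_j(x)\neq0$ remain, at most one for each value of $c(j)$. As $\eta\to0$, their points $x_j$ approach $x$ uniformly. With a small error we may thus replace $x_j$ by $x$ in the coefficients of $v$, and $\xi_j$ by a nearby unit vector of $F_x$. All coordinates of $\zeta_l(x)$ are then multiplied by the same factor
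\[
\exp\big(\ii\nu\tau_l^{-1}\langle w_l(\vfi'(x)),A_x\pi v\rangle\big).
\]
The result is a local model with $y=\vfi'(x)$, $A=A_x$ and $\zeta=\zeta(x)$.
\end{proof}

The local models form a compact family that does not depend on $\rho$, $\vfi'$, $\eta$ or $L$. By Lemmas~\ref{le:model} and~\ref{le:close}, there is a constant $H$, also independent of these, such that $f$ satisfies (P1), the bounds of (P2), and (P4)(b) at every point. Moreover $Df(\cC)\subset\cC^{K/2}$, and $\det Df$ changes sign within distance $O(1/L)$ of every point.

To check (P3), take a submanifold tangent to $\cC$ with curvature at most $L$ at $x$. In the chart $v\mapsto\Pi_x(v/L)$ it is a graph with bounded derivatives up to order $r+1$ at the origin. In this chart the derivatives of $f$ are bounded, and its differential is bounded below on $\cC_x$. By the inverse function theorem, the image has bounded curvature.

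The covering property in (P5) holds for every continuous $g$ with $\dist(g,\vfi')<\epsilon$. Indeed, let $Y\subset B(x,\rho)$ be one of the chosen balls. By \eqref{eq:Y} and the homotopy invariance of the degree,
\[
g(Y)\supset B(\vfi(x_Y),2\epsilon)\supset B(\vfi(x),\epsilon).
\]

For fixed $L$, and after doubling $H$, all these properties persist under $C^R$-small perturbations. This proves Proposition~\ref{pr:maps} in Case A.

\subsection{Removing the uniformly expanding directions}\label{sec:saddles}

In Case B we change $f$ near each point $p=p_i$, $i=1,2$. This point is one of the $x_j$, with $c(j)=0$ and $\chi_j=1$ nearby. By our choices, $f(p)=p$. As $L\to\infty$, the maps
\[
\Phi_L(v)=\Pi_p^{-1}\circ f\circ\Pi_p(v/L)
\]
converge in $C^R$, near $0$, to a local model written in the chart $\Pi_p$. This model does not depend on $\rho$ or $\eta$, and it has $Q(0)=\Id$. Let $T_0$ be its derivative at $0$.

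Let $\cO$ be the open set of invertible linear maps of $T_pM$ that send $\cC_p^{2K}\setminus\{0\}$ into the interior of $\cC_p^{K/2}$. Write $v=(u,e)\in F_p\oplus E_p$, and $u=(u',u'')\in\RR^i\times\RR^{k-i}$ in orthonormal coordinates. Let $S$ be the identity of $\RR$ if $i=1$, and the rotation of $\RR^2$ by a right angle if $i=2$. Put
\[
T_1(u',u'',e)=(\nu Su',\nu u'',\nu^2e).
\]

We claim that a smooth path $T_s$ in $\cO$ joins $T_0$ to $T_1$. By Lemma~\ref{le:model}(1) and \eqref{eq:DPhi}, both $T_0$ and $(u,e)\mapsto(\nu u,\nu^2e)$ satisfy the conditions
\begin{gather*}
|\pi Tv-\nu\pi v|\le\tfrac\nu4|\pi v|,\qquad|Tv|\le2K_0\nu|\pi v|\qquad(v\in\cC_p^{2K}),\\
\nu^{-2}T|_{E_p}=\Id+O(\nu^2).
\end{gather*}
These conditions are convex and, for small $\nu$, they imply $T\in\cO$. So we may follow the segment between the two maps, and then rotate $u'$ if $i=2$.

Put $\|v\|^2=|u|^2+|e|^2$. Fix a smooth non-decreasing function $\chi$ on $\RR$, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[\frac34,\infty)$. We modify $\Phi_L$ in two steps.

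\smallskip
\emph{First step.} On $\{\|v\|\le\theta\}$ replace $\Phi_L$ by
\[
v\mapsto T_{s(\|v\|)}\,v+\chi(\|v\|/\theta)\,\big(\Phi_L(v)-T_0v\big),
\]
where $s(t)=0$ for $t\ge\theta/2$ and $s(t)=1$ for $t\le\theta_1$. Taking $\theta_1/\theta$ small, we can make $|ts'(t)|$ as small as we wish. If also $\theta$ is small and $L$ is large, the derivative of the new map stays in a fixed compact subset of $\cO$ on $\{\|v\|\le2\theta\}$. Its $C^R$ norm is bounded independently of $L$, and it equals $T_1$ on $\{\|v\|\le\theta_1\}$.

\smallskip
\emph{Second step.} On $\{\|v\|\le\theta_1\}$ replace $T_1$ by
\begin{equation}\label{eq:saddle}
(u',u'',e)\mapsto\big(\nu Su',\ \nu\,\omega(\|v\|)\,u'',\ \nu^2\psi(\|v\|)\,e\big),
\end{equation}
where
\[
\psi(t)=\delta+(1-\delta)\chi\Big(\frac t{\theta_1}\Big),\qquad
\log\omega(t)=-\log(2\nu L)\cdot\chi\Big(\frac{\log(\theta_1/4t)}{C_1\log L}\Big),
\]
and $\delta=L^{-C_2}$ with $C_2\ge1$. Both functions are non-decreasing and equal $1$ near $\theta_1$. We have $\psi=\delta$ on $[0,\theta_1/2]$, $\omega=1$ on $[\theta_1/4,\theta_1]$, and $\omega=1/(2\nu L)$ near $0$. We fix $C_1$ so large that $t\omega'(t)\le\omega(t)/(100K)$. The derivatives of $\omega$ up to order $R$ are then bounded by a fixed power of $L$.

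\smallskip
Let $\tilde f$ be the map of $M$ obtained from these modifications at $p_1$ and $p_2$. We take $\theta$ so small that $\dist(\tilde f,\vfi')<\epsilon$, that the regions $\{\|v\|\le2\theta\}$ lie in $V_1$, and that on these regions and their images the cone field $\cC$ lies, in the chart, strictly between $\cC_p^{K/2}$ and $\cC_p^{2K}$. We check the properties of Proposition~\ref{pr:maps} for $\tilde f$.

Let $\dot v=(\dot u,\dot e)\in\cC_p^{2K}$, so that $\|\dot v\|\le8K|\dot u|$. The $F_p$-component of its image under the derivative of \eqref{eq:saddle} is
\[
\nu\operatorname{diag}(S,\omega\Id)(\dot u+\dot u_1),\qquad\text{with }|\dot u_1|\le|\dot u|/10.
\]
The $E_p$-component is $O(\nu^2)|\dot v|$ where $\omega=1$, and it is $\nu^2\delta\dot e$ elsewhere. For small $\nu$ it is shorter than the $F_p$-component, so the cone field is strictly invariant. The derivative of $\tilde f$ carries an extra factor $L$, and $\nu L\omega\ge1/2$. Hence $\tilde f$ multiplies the length of vectors in $\cC$ by at least a constant, and the volume of $k$-planes in $\cC$ by at least a constant times $L$. This gives (P1). Property (P2) is unchanged.

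Where $\|v\|>\theta_1/4$, property (P3) follows as for $f$. Where $\|v\|<\theta_1/2$, write the submanifold as a graph $e=e(u)$ with bounded derivatives at the given point. Its image is the graph of $\nu^2\delta\,e\circ h^{-1}$, where $h(u)$ is the $F_p$-component of the image of $(u,e(u))$. The derivatives of $h^{-1}$ up to order $r+1$ are bounded by a power of $L$ that does not involve $C_2$. We choose $C_2$ so large that the derivatives of the new graph are at most $1$. This gives (P3).

At each point, either $\omega$ or $\psi$ is locally constant, so the derivative of \eqref{eq:saddle} is block triangular. Since $\omega',\psi'\ge0$, its determinant is at least $\nu^{k+2m}\omega^{k-i}\delta^m$. So (P4)(a) holds on $\{\|v\|\le2\theta\}$, while (P4)(b) still holds at all other points. Property (P5) holds as before. Finally, the eigenvalues of $D\tilde f(p_i)$ are those of $\nu LS$, together with $1/2$ if $k>i$, and $L\nu^2\delta<1$. This gives (P6).

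None of the constants above depends on $\rho$ or $L$. After enlarging $H$ once more, the properties persist under $C^R$-small perturbations of $\tilde f$. The proof of Proposition~\ref{pr:maps} is complete.

\section{Properties of the maps}\label{sec:properties}

Let $g$ satisfy (P1)--(P4). In this section and the next, $C$ and $c$ denote positive constants that depend only on $M$, $\pi$, $K$ and $H$, and $L$ is large in terms of them. We write $x_n=g^n(x)$, and we measure the proximity to the critical set by
\[
\fD(x)=-\frac{\log\Delta(x)}{\log L}.
\]
Note that $\Delta$ has Lipschitz constant at most $CL^{H}$, and gradient at most $CL$ outside $V_1$. Put
\[
\gamma=\min\Big\{\frac1r,\frac1{2H}\Big\},\qquad H_1=\frac{k+1}\gamma,\qquad a_q=\frac q2+H_1(q-1)\quad(q\ge1).
\]
Our goal is the following estimate.

\begin{proposition}\label{pr:tail}
For every $n\ge1$, all points $x$ outside a set of volume at most $Ce^{-cn^{1/5}}$ satisfy
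\begin{equation}\label{eq:tail}
\sum_{\substack{0\le j<n\\ \fD(x_j)\ge a_Q}}\fD(x_j)\le\frac n{4Q}\qquad\text{for all integers }Q\ge1.
\end{equation}
\end{proposition}

\subsection{Admissible manifolds and plaques}

An immersed $k$-dimensional manifold is \emph{admissible} if it is tangent to $\cC$ and has curvature at most $H$ everywhere. By (P1) and (P3), the composition of its immersion with $g^n$ is again admissible. We denote by $d_n$, $\vol_n$ and $B_n(x,s)$ the intrinsic distance, volume and balls for this composition. All of them live on the same abstract manifold.

Fix a small constant $s_0<1/(10H)$ with the following property. If an intrinsic ball $B(x,s)$ of an admissible manifold is relatively compact and $s\le10s_0$, then $B(x,3s/4)$ lies in a graph of slope at most $1/10$ over a round ball of the tangent space at $x$. On this smaller ball, intrinsic distances are at most twice the ambient ones, and volumes are comparable to Euclidean ones.

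A point $x$ is \emph{interior} if $B(x,5s_0)$ is relatively compact. A \emph{plaque} is a ball of radius at most $2s_0$ centred at an interior point of an admissible manifold.

Increasing $H$ and decreasing $s_0$ if necessary, we can cover $M$ by finitely many smoothly foliated boxes, whose leaves consist of interior points of admissible discs of bounded volume. It suffices to take the discs $u\mapsto\Pi_x(u+e)$, with $u\in F_x$ and $e\in E_x$ small. By Fubini's theorem, it is enough to prove Proposition~\ref{pr:tail} for $\vol_0$ on the interior points of one such disc.

\begin{lemma}\label{le:cover}
Let $y$ belong to a plaque $D$. Then $B_1(y,10s_0)\subset B_0(y,9/L)$, and $y$ is interior for every $d_n$ with $n\ge1$. Moreover, any $X\subset D$ is covered by $CL^k$ plaques $B_1(y,s_0)$ with $y\in X$. If $X$ lies in $V_3$, then $C$ such plaques suffice.
\end{lemma}

\begin{proof}
The points of $B_0(y,s_0)$ that lie in $V_1$ form at most two sets of diameter at most $4/L$. So a path from $y$ that leaves $B_0(y,9/L)$ has length at least $1/L$ outside $V_1$. By (P2), its image has length at least $1/H>10s_0$. This gives the inclusion, and the second assertion follows by induction.

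Now take a maximal $s_0$-separated subset of $X$ for $d_1$. The balls $B_1(y,s_0/2)$ around its points are disjoint, and they lie within $d_0$-distance $9/L$ of $X$. Each has $\vol_0$ at least $cL^{-k}$, because $\|Dg\|\le HL$. The $9/L$-neighbourhood of $X$ has volume at most $C$, and at most $CL^{-k}$ if $X$ lies in $V_3$.
\end{proof}

The same argument gives a fact that we use twice below. For a path starting at $x$,
\begin{equation}\label{eq:path}
\begin{gathered}
\text{if $x_j\notin V_2$ and its $d_{j+1}$-length is $s\le10s_0$, then}\\
\text{its $d_j$-length is at most $Hs/L$ and its $j$-th image avoids $V_1$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{le:sublevel}
If $D$ is a plaque of radius $s\ge L^{-1/2}$, then for all $t>0$
\[
\vol_0\{y\in D:\Delta(y)\le t\}\le Ct^\gamma s^k.
\]
\end{lemma}

\begin{proof}
We may assume $t\le1$. Points satisfying (P4)(a) contribute only if $t\ge L^{-H}$. In that case their volume is at most $CL^{-k}\le Cs^kL^{-1/2}\le Cs^kt^{\gamma}$.

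Let $y$ satisfy (P4)(b). Parametrize the manifold near $y$ as a graph over $T_yD$, and rescale the parameter by $L$. Then $\Delta$ becomes a function $\hat\Delta$ with bounded $C^{r+1}$ norm on a ball of fixed radius. Since the curvature is at most $H$, the $r$-jet of $\hat\Delta$ at $0$ is $O(1/L)$-close to that of $\Delta_y|_{T_yD}$. Hence there are $j\le r$ and a unit vector $w$ such that $|\partial_w^j\hat\Delta|\ge c$ on a smaller ball of fixed radius.

For $j\ge1$, a function on an interval whose $j$-th derivative has modulus at least $c$ lies in $[-t,t]$ on a set of length at most $Ct^{1/j}$. We apply this to the lines parallel to $w$. We find that $\{\hat\Delta\le t\}$ occupies a proportion at most $Ct^{1/r}$ of the smaller ball, which is trivially true for $j=0$ as well. The points of $D$ that satisfy (P4)(b) are covered by $C(sL)^k$ such neighbourhoods, each of volume at most $CL^{-k}$.
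\end{proof}

For $q\ge1$, let $\mathcal A_q$ be the set of $y\in M$ such that
\begin{equation}\label{eq:Aq}
\#\{0\le i<q:y_i\in V_2\}>\frac q{4H}
\quad\text{or}\quad
\Delta(y_i)\le L^{-q/2-H_1i}\text{ for some }0\le i<q.
\end{equation}
Define $\mathcal A_q^+$ in the same way, with $V_3$ in place of $V_2$ and with the bound on $\Delta$ doubled.

\begin{lemma}\label{le:Aq}
For every plaque $D$ and every $q\ge1$ we have $\vol_0(D\cap\mathcal A_q^+)\le L^{-cq}$.
\end{lemma}

\begin{proof}
For a word $w\in\{0,1\}^q$, let $M(w)$ be the supremum, over all plaques, of the volume of the set of $y$ such that $y_i\in V_3$ exactly when $w_i=1$. Lemma~\ref{le:cover} and the lower bounds for the $k$-dimensional Jacobian in (P2) and (P1) give
\[
M(0w)\le CL^k(H/L)^kM(w),\qquad M(1w)\le C(H/L)\,M(w).
\]
So $M(w)\le C^{q+1}L^{-\sum_i w_i}$. Summing over the words, we see that the first condition defining $\mathcal A_q^+$ holds on a set of volume at most $C^{q}L^{-q/(4H)}$.

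For the second condition, note that $\vol_0\le\vol_i$, and that $D$ is covered by $(CL^k)^i$ plaques of radius between $s_0$ and $2s_0$ for $d_i$. By Lemma~\ref{le:sublevel}, the volume in question is at most
\[
\sum_{i\ge0}(CL^k)^i\cdot CL^{-\gamma q/2-\gamma H_1i}\le CL^{-\gamma q/2}.
\]
The constants are absorbed when $L$ is large.
\end{proof}

\subsection{Regular times}

We call $n\ge0$ a \emph{regular time} for $x$ if
\[
\#\{j\le i<n:x_i\in V_2\}\le\frac{n-j}{4H}\qquad\text{for all }0\le j<n.
\]
In Case A every time is regular. In general, the regular times are those at which the sequence $\#\{i<n:x_i\in V_2\}-n/(4H)$ is less than or equal to all its earlier values. Consequently,
\begin{equation}\label{eq:gap}
\text{if $n$ is regular and none of $n+1,\dots,n+i$ is, with $i\ge1$, then $x_n\in\mathcal A_i$.}
\end{equation}

\begin{lemma}\label{le:regular}
Let $n$ be a regular time for an interior point $x$. Then $d_j(x,y)\le L^{-(n-j)/2}$ for all $y\in B_n(x,3s_0)$ and $0\le j\le n$. Moreover the density $d\vol_n/d\vol_0$ varies by a factor of at most $C$ on this ball.
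\end{lemma}

\begin{proof}
Join $x$ to $y$ by a path of $d_n$-length less than $3s_0$, and let $l_j$ be its $d_j$-length. By (P1) we always have $l_j\le Hl_{j+1}$. By \eqref{eq:path}, $l_j\le Hl_{j+1}/L$ if $x_j\notin V_2$ and $l_{j+1}\le10s_0$. Backward induction gives
\[
l_j\le3s_0H^{n-j}L^{-(1-1/(4H))(n-j)}\le3s_0L^{-(n-j)/2}.
\]

Along an admissible manifold, the logarithm of the $k$-dimensional Jacobian of $g$ has gradient at most $CL$ outside $V_1$, and at most $CL^H$ everywhere. If $x_j\notin V_2$, its variation along the $j$-th image of the path is at most $CLl_j\le Cl_{j+1}$. If $x_j\in V_2$, then $n-j\ge4H$ and the variation is at most $CL^Hl_j\le CL^{-(n-j)/4}$. The sum over $j<n$ is bounded.
\end{proof}

Fix an admissible disc of bounded volume, and an integer $H_2\ge2H+2H_1+4$.

\begin{lemma}\label{le:product}
Let $0\le n_1<\dots<n_s$ satisfy $n_{l+1}-n_l\ge H_2q$. Let $X$ be the set of interior points $x$ such that every $n_l$ is regular for $x$ and $x_{n_l}\in\mathcal A_q$. Then $\vol_0(X)\le CL^{-cqs}$.
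\end{lemma}

\begin{proof}
Let $Y_l$ be a maximal $s_0$-separated subset of $X$ for $d_{n_l}$. Let $U_l$ be the disjoint union of the balls $B_{n_l}(y,s_0/2)$, $y\in Y_l$. Put $U_{s+1}=X$. We claim that, for $1\le l\le s$,
\begin{equation}\label{eq:nest}
U_{l+1}\subset\bigcup_{y\in Y_l}\{z\in B_{n_l}(y,2s_0):z_{n_l}\in\mathcal A_q^+\}.
\end{equation}
This is clear for $l=s$. For $l<s$, let $z\in B_{n_{l+1}}(x,s_0/2)$ with $x\in X$. Lemma~\ref{le:regular} gives
\[
d_{n_l+i}(x,z)\le L^{-(H_2-1)q/2}\le L^{-(H+H_1+3/2)q}\qquad(0\le i<q).
\]
Thus $z_{n_l+i}\in V_3$ whenever $x_{n_l+i}\in V_2$, and the values of $\Delta$ at these two points differ by less than $L^{-q/2-H_1q}$. Hence $z_{n_l}\in\mathcal A_q^+$. For $d_{n_l}$, the point $z$ is within $s_0$ of $x$, and $x$ is within $s_0$ of $Y_l$. This proves \eqref{eq:nest}.

By Lemma~\ref{le:Aq} and bounded distortion, the term of \eqref{eq:nest} indexed by $y$ has volume at most $CL^{-cq}\vol_0B_{n_l}(y,s_0/2)$. So $\vol_0(U_{l+1})\le CL^{-cq}\vol_0(U_l)$. Since $\vol_0(U_1)\le C$, the lemma follows with a smaller $c$.
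\end{proof}

\subsection{Recurrence to the critical set}

\begin{proof}[Proof of Proposition~\ref{pr:tail}]
Let $N_q(x)$ be the number of regular times $j<n$ with $x_j\in\mathcal A_q$. Put $\beta=1/(24(H_1+1))$. We first show that the interior points outside a set of volume $Ce^{-cn^{1/5}}$ satisfy
\begin{equation}\label{eq:Nq}
N_q(x)\le\beta n/q^4\qquad\text{for all }q\ge1.
\end{equation}

Suppose this fails for some $q$. Then one residue class modulo $H_2q$ contains at least $s=\lceil\beta n/(H_2q^5)\rceil$ of the times counted by $N_q$. There are at most $(en/s)^s$ choices for these $s$ times. By Lemma~\ref{le:product}, the corresponding set has volume at most
\[
C\big(eH_2\beta^{-1}q^5L^{-cq}\big)^s\le Ce^{-2qs}.
\]
Now $qs\ge\max\{q,\,cn/q^4\}$, so $2qs\ge q+cn^{1/5}$. Summing over $q$ proves the assertion.

Assume \eqref{eq:Nq}. Let $j<n$ satisfy $\fD(x_j)\ge a_q$, and let $j-i$ be the last regular time not exceeding $j$. If $i<q$, then $x_{j-i}\in\mathcal A_q$ by the second condition in \eqref{eq:Aq}. If $i\ge q$, then $x_{j-i}\in\mathcal A_i$ by \eqref{eq:gap}. Therefore
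\[
\#\{j<n:\fD(x_j)\ge a_q\}\le qN_q+\sum_{i\ge q}N_i\le\frac{3\beta n}{q^3}.
\]
In particular $\fD(x_j)$ is finite for all $j<n$. Since $a_{q+1}\le(H_1+1)q$, the sum in \eqref{eq:tail} is at most
\[
\sum_{q\ge Q}a_{q+1}\frac{3\beta n}{q^3}\le\frac{6(H_1+1)\beta n}Q=\frac n{4Q}.\qedhere
\]
\end{proof}

The proof also shows that \emph{almost every interior point has infinitely many regular times}. Indeed, if $j$ were the last one, then \eqref{eq:gap} would give $N_q\ge1$ for all $q$ and all $n>j$. Thus \eqref{eq:Nq} would fail for every large $n$.

\section{Exactness and absolutely continuous measures}\label{sec:measure}

\subsection{Open sets reach a definite size}

\begin{lemma}\label{le:ball}
There is $\rho_0>0$, depending only on $M$, $\pi$, $K$ and $H$, such that some iterate of every non-empty open set $U$ contains a ball of radius $\rho_0$.
\end{lemma}

\begin{proof}
Choose in $U$ an interior point of an admissible disc with infinitely many regular times. By Lemma~\ref{le:regular}, some iterate of $U$ contains a plaque of radius $s_0$. So it is enough to find in this plaque a point $z$ such that
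\begin{equation}\label{eq:good}
g(B(z_n,s))\supset B(z_{n+1},c_1Ls)\qquad\text{for all $n\ge0$ and }0<s\le c_1/L,
\end{equation}
where $c_1$ is a constant, and to know that this iterate of $U$ contains a neighbourhood of $z$.

We first arrange the second requirement. By Proposition~\ref{pr:tail} we may choose the starting point $x$ so that \eqref{eq:tail} holds for all large $n$. Then $\fD(x_j)$ is finite for every $j$, and $\max\{\fD(x_j),0\}=o(j)$. Let $D$ be a plaque contained in an iterate of $U$, as above, and let $\tilde D\subset U$ be the corresponding piece of the initial disc. We need $z$ to come from a point of $\tilde D$ whose first iterates are not critical. For this it is enough to choose the regular time $n$ so that
\begin{equation}\label{eq:noncrit}
\Delta(x_j)>2\sup\{|\Delta(y_j)-\Delta(x_j)|:y\in B_n(x,4L^{-1/2})\}\qquad(0\le j<n),
\end{equation}
and to look for $z$ in $B_n(x,4L^{-1/2})$.

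Such times exist. By the proof of Lemma~\ref{le:regular}, the supremum in \eqref{eq:noncrit} is at most $CL^{-(n-j)/2}$ if $x_j\notin V_2$, and at most $CL^{-1/2-(n-j)/4}$ if $x_j\in V_2$. So \eqref{eq:noncrit} holds at a regular time $n$ as soon as
\begin{equation}\label{eq:pliss}
\fD(x_j)\le(n-j)/5\qquad(0\le j<n).
\end{equation}
To obtain \eqref{eq:pliss} we run the argument of Section~\ref{sec:properties} with two harmless changes: replace $q/2$ by $q/10$ in \eqref{eq:Aq} and in the definition of $a_q$, and take a smaller constant $\beta$. Only the values of $c$ and $C$, and the lower bound for $L$, are affected. For almost every $x$ and all large $n$ this gives
\[
\sum_{\substack{j<n\\ \fD(x_j)\ge1/10}}\fD(x_j)\le6(H_1+1)\beta n.
\]
By \eqref{eq:gap} and \eqref{eq:Nq}, at most $\sum_iN_i\le2\beta n$ times below $n$ are not regular. An index $j$ violates \eqref{eq:pliss} at no more than $5\fD(x_j)$ later times, and at none if $\fD(x_j)<1/10$. For small $\beta$, at least half of the times below $n$ are therefore regular and satisfy \eqref{eq:pliss}. We choose $x$ with this property and fix such a time, so large that the ball in \eqref{eq:noncrit} lies in $U$. The corresponding iterate of $g$ is a local diffeomorphism at all points of that ball.

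It remains to find $z$. Count time from the chosen moment on, and call $y^{-1}$ the centre of the ball. By Lemma~\ref{le:sublevel} there is a constant $t_0>0$ such that every plaque of radius $L^{-1/2}$ has a point outside $V_3$ where $\Delta\ge t_0$. Here we also use that the part of the plaque in $V_3$ has volume $O(L^{-k})$. Choose inductively
\[
y^n\in B_n(y^{n-1},L^{-1/2})\quad\text{with}\quad\Delta(g^ny^n)\ge t_0,\quad g^ny^n\notin V_3.
\]
Let $X_n$ be the closure of $B_{n+1}(y^n,2L^{-1/2})$. By \eqref{eq:path} it lies within $d_n$-distance $2HL^{-3/2}$ of $y^n$. So the compact sets $X_n$ are nested, and they lie in $B_0(y^{-1},2L^{-1/2})$. A point $z$ in their intersection satisfies $z_n\notin V_2$ and $\Delta(z_n)\ge t_0/2$ for all $n$. Then $\|Dg(z_n)^{-1}\|\le C/L$, and $\|D^2g\|\le HL^2$ on $B(z_n,1/L)$. The inverse function theorem gives \eqref{eq:good}.

Since $c_1L>2$, the iterates of any neighbourhood of $z$ eventually contain a ball of radius $c_1/L$ around $z_n$. One step later they contain a ball of radius $\rho_0=c_1^2$.
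\end{proof}

\subsection{Existence of the measure}

Let $\cS$ be the critical set. Put $\dist_\delta(x,\cS)=\dist(x,\cS)$ if this is less than $\delta$, and $\dist_\delta(x,\cS)=1$ otherwise. We use the following case of \cite[Theorem~1.1]{Go}, together with \cite[Lemma~5.6]{ABV} for the last assertion.

\begin{theorem}\label{thm:cited}
Let $g:M\to M$ be a $C^2$ map all of whose iterates are transitive. Assume that $\cS$ is non-empty and has zero volume, and that $\|Dg(x)^{-1}\|^{-1}\ge b\dist(x,\cS)$ for some $b>0$. Assume also that there is $\lambda>0$ with the following property. For every $\alpha>0$ there are $\delta,b'>0$ such that the set of $x$ with
\[
\sum_{j<n}\log\|Dg(x_j)^{-1}\|^{-1}<\lambda n
\quad\text{or}\quad
\sum_{j<n}-\log\dist_\delta(x_j,\cS)>\alpha n
\]
has volume $O(e^{-b'n^{1/5}})$. Then $g$ has a unique absolutely continuous invariant probability. It is mixing and satisfies item \textup{(4)} of Definition~\ref{def:viana}. Moreover, every forward invariant set of positive volume contains almost all of some ball.
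\end{theorem}

The non-flatness conditions of \cite{ABV,Go} follow, with exponent $d$, from the lower bound assumed here. Indeed, $\|Dg^{-1}\|^{-1}$ and $|\det Dg|$ are Lipschitz functions, bounded below by $b\dist(\cdot,\cS)$ and by its $d$-th power.

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
We may assume that $F$ is smooth. If it has rank $d-1$, then $M$ has a line field and so $\chi(M)=0$. In that case we replace $F$ by a trivial line subbundle. As $d\ge3$, we may thus assume $1\le k\le d-2$. We use Case A for Theorem~\ref{thm:A} and Case B for Theorem~\ref{thm:B}. Fix $\epsilon>0$ so small that maps at distance less than $6\epsilon$ are homotopic. We need the following property of $\vfi$:
\begin{equation}\label{eq:mixing}
\text{for some $n$, any two points are joined by an $\epsilon/2$-chain with $n$ steps.}
\end{equation}
If $\vfi$ is chain recurrent, this holds for every $\epsilon$ because $M$ is connected; see \cite{RW}. Otherwise, we deform $\vfi$ near finitely many points so that the image of every ball of radius $\epsilon/2$ is $\epsilon/2$-dense. Then \eqref{eq:mixing} holds with $n=2$.

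Take $\pi$, $K$ and $H$ from Proposition~\ref{pr:maps}, then $\rho<\min\{\rho_0,\epsilon/2\}$, and then a large $L$. Let $\cU$ be the resulting open set. It suffices to find a non-empty open subset of $\cU$ with the required properties.

\smallskip
\emph{Exactness.} If $g^n(U)$ contains $B(x,\rho)$, then by (P5) the set $g^{n+1}(U)$ contains $B(x',\rho)$ for every $x'$ with $\dist(x',\vfi(x))<\epsilon/2$. Lemma~\ref{le:ball} and \eqref{eq:mixing} show that every $g\in\cU$ is exact. In particular all its iterates are transitive.

\smallskip
\emph{Non-flatness.} By Thom's transversality theorem \cite[Chapter~II]{GG}, $\cU$ contains a smooth map $g_0$ whose $1$-jet is transverse to all strata of jets of constant corank. Near a critical point of corank $j$, choose an invertible block of size $d-j$ in the Jacobian matrix. Let $\Theta(x)$ be its Schur complement, a $j\times j$ matrix. Transversality means that $\Theta$ is a submersion there, and this remains true for all $g$ that are $C^2$-close to $g_0$. Locally, $\cS$ is the preimage under $\Theta$ of the set of singular matrices. Also $\|Dg^{-1}\|^{-1}$ is comparable to the distance from $\Theta$ to that set. By compactness, every $g$ in a neighbourhood $\cU'\subset\cU$ of $g_0$ satisfies $\Leb(\cS)=0$ and $\|Dg(x)^{-1}\|^{-1}\ge b\dist(x,\cS)$ for some $b>0$.

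\smallskip
\emph{Expansion and slow recurrence.} Let $g\in\cU'$. Since $\|Dg\|\le HL$,
\[
\log\|Dg(x)^{-1}\|^{-1}\ge\Big(1-\frac{\fD(x)}2\Big)\log L-(d-1)\log H.
\]
If $x$ satisfies \eqref{eq:tail}, then the case $Q=1$, where $a_1=1/2$, gives $\sum_{j<n}\fD(x_j)\le3n/4$. Hence
\[
\frac1n\sum_{j<n}\log\|Dg(x_j)^{-1}\|^{-1}\ge\frac58\log L-(d-1)\log H\ge\lambda:=\frac12\log L.
\]
Given $\alpha>0$, choose $Q>\log L/(2\alpha)$. The function $\Delta$ is Lipschitz and vanishes on $\cS$. So there is $\delta>0$ such that $\dist(x,\cS)<\delta$ implies
\[
\fD(x)\ge a_Q\quad\text{and}\quad-\log\dist(x,\cS)\le2\fD(x)\log L.
\]
Then \eqref{eq:tail} gives $\sum_{j<n}-\log\dist_\delta(x_j,\cS)\le\alpha n$. By Proposition~\ref{pr:tail}, the hypotheses of Theorem~\ref{thm:cited} hold. By the Borel--Cantelli lemma, so does item (2) of Definition~\ref{def:viana}.

\smallskip
\emph{Equivalence to volume.} Let $\mu$ be the measure given by Theorem~\ref{thm:cited}, and let $X$ be the set where its density is positive. The set $X'=\bigcap_{n\ge0}g^{-n}(X)$ is forward invariant and has full $\mu$-measure. So it contains almost all of some ball $U$. Take $n$ with $g^n(U)=M$. Then $M\setminus X\subset g^n(U\setminus X')$, which has zero volume. Thus every $g\in\cU'$ is Viana-like, and Theorem~\ref{thm:A} is proved.

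\smallskip
\emph{Absence of uniformly expanding directions.} Suppose that, in Case B, some $g\in\cU'$ has a uniformly expanding direction. Over the constant orbit of a hyperbolic fixed point, its fibre is a non-zero invariant subspace of the unstable space. By (P6) it has dimension one at the first fixed point and dimension two at the second. This contradiction proves Theorem~\ref{thm:B}.
\end{proof}

\appendix

\section{Transverse loops by convex integration}\label{sec:appendix}

Here we prove Proposition~\ref{pr:loops}. We regard a projection $\pi$ as a $1$-form on $M$ with values in $\RR^N$. We write $\partial$ for the derivative along the action $\zeta\mapsto e^{\ii s}\zeta$ on $Z$, and $\langle h\rangle$ for the average of a function $h$ over the orbits. If $\langle h\rangle=0$, then $\partial h_1=h$ has a smooth solution, namely the average of $s\,h(e^{\ii s}\zeta)$ as $s$ runs over one period starting at $0$.

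The function $\alpha(\zeta)=\operatorname{Re}\sum_{c=0}^d\zeta_c^{\,c+1}$ is non-constant on every orbit. For each real $t$, the same is true of $h(t,\zeta)=\cos(t+\alpha(\zeta))$. So there are smooth functions $\beta(t,\zeta)$ and $\sigma(t,\zeta)$, periodic in $t$, with
\begin{equation}\label{eq:cohom}
\partial\beta=\frac{h-\langle h\rangle}{\langle h^2\rangle-\langle h\rangle^2},\qquad
\partial\sigma=1-h\,\partial\beta.
\end{equation}

\begin{lemma}\label{le:step}
Let $\pi$ be a projection onto $F$ whose kernel has rank at least two. Let $w$ be a section of $F$ supported in a closed coordinate ball. Suppose that some smooth function $u$ satisfies $du|_{\ker\pi}\ne0$ on that ball. Then for every $\epsilon'>0$ there are a projection $\pi'$ onto $F$, a number $\tau>0$ and a smooth map $\Psi:M\times Z\to M$ such that, for all $(y,\zeta)$,
\begin{gather*}
\|\pi'-\pi\|<\epsilon',\qquad\dist(\Psi(y,\zeta),y)<\epsilon',\\
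\|\Psi(\cdot,\zeta)^*\pi'-\pi\|<\epsilon',\qquad|\tau^{-1}\pi'(\partial\Psi(y,\zeta))-w(y)|<\epsilon'.
\end{gather*}
\end{lemma}

\begin{proof}
The ball is contractible and $\ker\pi$ has rank at least two. So there are sections $e_1,e_2$ of $\ker\pi$ and a $1$-form $\vartheta$ vanishing on $F$ such that, on the ball,
\[
du(e_1)=0,\quad du(e_2)=1,\quad\vartheta(e_1)=1,\quad\vartheta(e_2)=0.
\]
For small $\kappa>0$ put $\delta=\kappa^2$ and $t=u(y)/\delta$, and define
\begin{align*}
\pi'(v)&=\pi(v)+\kappa\cos(u/\delta)\,\vartheta(v)\,w,\\
\Psi(y,\zeta)&=\Pi\Big(y+\delta\big[\beta(t,\zeta)\,e_1(y)+\alpha(\zeta)\,e_2(y)+\kappa\,\sigma(t,\zeta)\,w(y)\big]\Big).
\end{align*}
Then $\pi'$ is a projection onto $F$, and the first two inequalities hold for small $\kappa$. For a unit vector $v\in T_yM$ we have
\[
D_y\Psi\,v=v+du(v)\,\partial_t\beta\,e_1+O(\kappa).
\]
Since $\pi e_1=0$, this gives $\pi'(D_y\Psi\,v)=\pi v+O(\kappa)$, which is the third inequality.

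Next,
\[
\partial\Psi=\delta\,[\partial\beta\,e_1+\partial\alpha\,e_2+\kappa\,\partial\sigma\,w]+O(\delta^2),
\qquad\text{so}\qquad
\pi(\partial\Psi)=\kappa\delta\,\partial\sigma\,w(y)+O(\delta^2).
\]
For $y\in\supp w$ we have $u(\Psi)/\delta=t+\alpha+O(\kappa)$ and $\vartheta(\partial\Psi)=\delta\,\partial\beta+O(\delta^2)$. For every $y$ we have $w(\Psi)=w(y)+O(\delta)$. Using \eqref{eq:cohom}, we conclude that for every $y$
\[
\pi'(\partial\Psi)=\kappa\delta\big[(\partial\sigma+h\,\partial\beta)\,w(y)+O(\kappa)\big]=\kappa\delta\,[w(y)+O(\kappa)].
\]
This is the last inequality, with $\tau=\kappa\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:loops}]
Let $\pi_0$ be the orthogonal projection onto $F$. Cover $M$ by the interiors of finitely many small closed balls, on each of which some function $u$ satisfies $du|_{\ker\pi_0}\ne0$. This condition also holds for all projections that are $C^0$-close to $\pi_0$. Choose functions supported in these balls whose squares add up to one, and multiply them by local orthonormal frames of $F$. This gives sections $w_1,\dots,w_J$ with $\sum_l\langle w_l,v\rangle w_l=v$ on $F$.

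Start with $G_0(y)=y$. Given $\pi_{l-1}$ and $G_{l-1}:M\times Z^{l-1}\to M$, apply Lemma~\ref{le:step} to $\pi_{l-1}$ and $w_l$, with a tolerance $\epsilon_l$. Let $\pi_l$, $\tau_l$ and $\Psi_l$ be the result, and put
\[
G_l(y,\zeta_1,\dots,\zeta_l)=\Psi_l\big(G_{l-1}(y,\zeta_1,\dots,\zeta_{l-1}),\zeta_l\big).
\]
The vector $\tau_l^{-1}\pi_l(\partial_lG_l)$ is $\epsilon_l$-close to $w_l\circ G_{l-1}$. For $j<l$, the vectors $\tau_j^{-1}\pi_l(\partial_jG_l)$ and $\tau_j^{-1}\pi_{l-1}(\partial_jG_{l-1})$ differ by at most $\epsilon_l\tau_j^{-1}\sup|\partial_jG_{l-1}|$. Since $\epsilon_l$ is chosen after $G_{l-1}$ and the earlier $\tau_j$, the total of these errors can be made as small as we wish. The same holds for $\|\pi_l-\pi_0\|$ and $\dist(G_l(y,\cdot),y)$, for all $l$. We take $\pi=\pi_J$ and $G=G_J$.
\end{proof}

\end{document}
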